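\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\hH}{\mathcal{H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}

\title[The largest families of space curves]
{Tilt stability and the largest families of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the maximal dimension of a family of integral curves of
degree $d$ in $\PP^3$ which lie on no surface of degree less than $s$,
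for all but finitely many pairs $(d,s)$ in Halphen's range $d>s(s-1)$.
The largest families consist of curves on rational scrolls of degree $s$.
The main step is a structure theorem for normal bundles with many
sections. It is obtained by applying the Bogomolov-Gieseker type
inequality on $\PP^3$ to a truncated free resolution.
\end{abstract}

\maketitle

\section{Introduction}

Halphen's problem asks for the maximal genus of a curve of degree $d$ in
$\PP^3$ which is not contained in a surface of degree less than $s$.
In the range $d>s(s-1)$, the answer proposed by Halphen was established by
Gruson-Peskine~\cite{GP}. In particular such a curve satisfies
\begin{align}\label{intro:GP}
g\le \frac{d^2}{2s}+\frac{(s-4)d}{2}+1,
\end{align}
with equality for complete intersections of type $(s,d/s)$.
A proof by wall-crossing in the derived category was later given by
Macr\`i-Schmidt~\cite{MS}.

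A parallel extremal problem concerns the number of parameters on which a
curve depends. Eisenbud-Harris~\cite{EH} computed the dimension of the Chow
variety of curves of degree $d$, and studied the largest families of
non-degenerate curves. For large $d$, the families they found lie on
planes and on surfaces of minimal degree respectively.
Lehmann~\cite{Leh} treated the dimension of Chow varieties of higher
dimensional cycles. In this paper, we solve the dimension problem under
Halphen's condition. We work over $\mathbb{C}$.

\subsection{Families of space curves}
For integers $d\ge 1$ and $s\ge 2$, consider the locus in the Chow variety
of $\PP^3$ formed by the integral curves of degree $d$ which lie on no
surface of degree less than $s$. We denote its dimension by $\delta(d,s)$.

\begin{prob}\label{prob}
Determine $\delta(d,s)$, and describe the families of that dimension.
\end{prob}

For $s=2$ this is the problem on non-degenerate curves considered
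in~\cite{EH}. We know of no answer in the literature for $s\ge3$.
A family of space curves of geometric genus $g$ has dimension at most
$g+O(d)$. So (\ref{intro:GP}) bounds $\delta(d,s)$ from above, while
complete intersections bound it from below. For $d=s^2$, these
classical bounds read
\begin{align*}
\frac13 s^3+O(s^2)\le \delta(s^2,s)\le s^3+O(s^2).
\end{align*}
We will see that neither has the correct leading term, which is $s^3/2$.

\subsection{Main result}
We write $t_+=\max\{t,0\}$, and set
\begin{align}\label{def:D}
D(d,s):=4s+\sum_{i\ge0}(d+1-is)_+ .
\end{align}
By a \textit{rational scroll} in $\PP^3$, we mean the birational image of
a $\PP^1$-bundle over $\PP^1$ under a morphism which sends the fibers to
lines.

\begin{thm}\label{thm:main}
There is an absolute constant $d_0$ with the following property.
If $s\ge2$, $d>s(s-1)$ and $d\ge d_0$, then
\begin{align*}
\delta(d,s)=D(d,s).
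\end{align*}
This dimension is attained by a family of smooth curves. In any irreducible
family attaining it, the general member lies on a rational scroll of
degree $s$.
\end{thm}

Since $d_0$ does not depend on $s$, only finitely many pairs in Halphen's
range are left out. Some pairs have to be left out, and the extremal curves
are in general far from having maximal genus
(cf.~Section~\ref{sec:append}). We do not compute the best value of $d_0$,
and we do not treat the range $d\le s(s-1)$.

\begin{rmk}
The Hilbert-Chow morphism is injective on reduced curves, and Halphen's
condition is open. So $D(d,s)$ is also the maximal dimension of an
irreducible component of the Hilbert scheme of smooth connected curves of
degree $d$ and arbitrary genus, among the components whose general member
lies on no surface of degree less than $s$.
\end{rmk}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
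The lower bound is a parameter count. For the upper bound, take a family of
dimension at least $d^2/2s$. Its tangent space at a general curve embeds in
the space of sections of the normal bundle $N$. The main step is to show
that most of these sections lie in a single line subbundle of $N$
(cf.~Proposition~\ref{prop:key}).

As a sheaf on $\PP^3$, the bundle $N(-2)$ has infinite tilt slope, so tilt
stability says nothing about it directly. We replace it by the low degree
part $G$ of its minimal free resolution. The complex $G$ lies in a tilt of
$\Coh(\PP^3)$, and satisfies
\begin{align*}
\chi(G)=h^0(N(-2)),\qquad \ch_2(G(2))\le d.
\end{align*}
As $\chi(G)$ is large, the Bogomolov-Gieseker type inequality forces $G$ to
have a subobject of large slope. We show that its image in $N(-2)$ has rank
one, and that the rest of $G$ contributes few sections.

It follows that the family is fibered into large subfamilies, each of which
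lies on a fixed surface. Castelnuovo's bound shows that this surface has
only $O(s)$ moduli. Adjunction theory then reduces the problem to a
computation on scrolls.

Several ingredients come from earlier work. The inequality we use was
proposed by Bayer-Macr\`i-Toda~\cite{BMT}, and proved for $\PP^3$ by
Macr\`i~\cite{Mac}. It was used to force and to constrain destabilizing
subobjects by Toda~\cite{Toda} for sheaves on divisors, and by
Macr\`i-Schmidt~\cite{MS} for ideal sheaves of curves.
Feyzbakhsh-Li~\cite{FL} bounded sections of bundles on curves by
Harder-Narasimhan filtrations on an ambient surface. Truncating a
resolution by degrees is a device familiar from the work of
Eisenbud-Schreyer~\cite{ES}. Studying a family through the normal bundle
and through general points imposed on the curve is the method of
Perrin~\cite{Per}.

\subsection{Plan of the paper}
Section~\ref{sec:back} states the results on tilt stability, curves and
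surfaces which we quote. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:proof}. Section~\ref{sec:append} compares the extremal
families with complete intersections.

\section{Background}\label{sec:back}

\subsection{Tilt stability}
We only need the twist by $\oO(2)$. For $A\in D^b\Coh(\PP^3)$ we write
\begin{align*}
\ch(A(2))=(r(A),c(A),w(A),e(A))\in\mathbb{Q}^4,
\end{align*}
with respect to the powers of the hyperplane class. The Riemann-Roch theorem
becomes
\begin{align}\label{RR}
\chi(A)=e(A)-\frac16c(A).
\end{align}
Let $\bB$ be the category of complexes $A$ with cohomology sheaves in
degrees $-1$ and $0$, such that
\begin{itemize}
\item $\hH^{-1}(A)$ is torsion free, and its subsheaves have slope $\le-2$;
\item the torsion free quotients of $\hH^0(A)$ have slope $>-2$.
\end{itemize}
It is the heart of a bounded t-structure. For a rational number
$0<\alpha<1$ and $0\ne A\in\bB$, we set
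\begin{align*}
u(A):=w(A)-\frac{\alpha^2}{2}r(A),\qquad \nu(A):=\frac{u(A)}{c(A)},
\end{align*}
with $\nu(A)=\infty$ if $c(A)=0$. The object $A$ is called semistable if
$\nu(A')\le\nu(A/A')$ for all $0\ne A'\subsetneq A$ in $\bB$.
We use the following facts from~\cite{BMT}, \cite{BMS}.
\begin{itemize}
\item On $\bB$ we have $c\ge0$, and $c=0$ implies $u\ge0$.
\item Harder-Narasimhan filtrations exist. If $A$, $A'$ are semistable and
$\nu(A)>\nu(A')$, then $\Hom(A,A')=0$.
\item The objects $\oO(-j)$ for $j\le1$, and $\oO(-j)[1]$ for $j\ge2$, are
semistable in $\bB$. Their slope is positive for $j\le1$, infinite for
$j=2$, and negative for $j\ge3$.
\end{itemize}

\subsection{Bogomolov-Gieseker type inequalities}
The classical Bogomolov inequality says that $c^2\ge2rw$ for slope
semistable torsion free sheaves. Its extension to $\bB$ is the first
inequality below~\cite[Corollary~7.3.2]{BMT}. The second one is the main
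result of~\cite{Mac}, in the equivalent form of~\cite[Theorem~4.2]{BMS}.

\begin{thm}\label{thm:BG}
Every semistable object of $\bB$ satisfies
\begin{align*}
c^2-2rw\ge0,\qquad \alpha^2(c^2-2rw)+4w^2-6ce\ge0.
\end{align*}
\end{thm}

We will apply it through the following lemma.

\begin{lem}\label{lem:chi}
Suppose that all the Harder-Narasimhan factors of $A\in\bB$ have slope in
$(0,\nu_0]$, with $\nu_0<\infty$. Then
\begin{align*}
\chi(A)\le\frac23\nu_0\left(u(A)+\frac{\alpha}{2}c(A)\right).
\end{align*}
\end{lem}
\begin{proof}
By additivity we may assume that $A$ is semistable. The second inequality
of Theorem~\ref{thm:BG} reads $6ce\le\alpha^2c^2+4wu$. By (\ref{RR}) and
$\alpha<1$, it gives $\chi(A)\le\frac23\nu(A)w$. If $r\le0$, then $w\le u$.
If $r>0$, then $u>0$ gives $c^2\ge2rw>\alpha^2r^2$, so that
$w\le u+\alpha c/2$.
\end{proof}

\subsection{Normal bundles}\label{subsec:normal}
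Let $C\subset\PP^3$ be an integral curve, with normalization
$f\colon\widetilde C\to\PP^3$. We write $\omega$ for the canonical bundle
of $\widetilde C$, and $E(t)$ for $E\otimes f^*\oO(t)$. The normal bundle is
\begin{align*}
N:=(f^*T_{\PP^3}/T_{\widetilde C})/\mathrm{torsion}.
\end{align*}
By the Euler sequence, $N(-1)$ is globally generated. We have
$\det N=\omega(4)(-R)$, where $R$ is the ramification divisor of $f$.

Let $B$ be an irreducible subvariety of the Chow variety, whose points are
integral curves $C_b$. After shrinking, $B$ is smooth and the
normalizations form a smooth family $\cC\to B$. For general $b$, the
characteristic map
\begin{align}\label{char}
T_bB\to H^0(\widetilde C_b,N)
\end{align}
is injective (cf.~\cite{AC}). Indeed, otherwise there is an analytic arc in
$B$ everywhere tangent to its kernel. Over this arc the map $\cC\to\PP^3$
has rank one, so $C_b$ is constant along the arc, which is absurd.

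\subsection{Classical results on curves and surfaces}
Suppose that a line bundle of degree $q$ on a smooth curve of genus $g$ has
$h+2$ independent sections, $h\ge1$, which define a birational map onto
the image. Castelnuovo's bound~\cite[Chapter~III]{ACGH} implies
\begin{align}\label{Cast}
g\le\sum_{i\ge1}(q-ih)_+\le\frac{q^2}{2h}.
\end{align}
We also need the following two theorems.

\begin{thm}[Hartshorne~\cite{Har}]\label{thm:Har}
Let $Y$ be a smooth connected curve of genus $\pi\ge1$ on a smooth
projective surface $S$. If $Y^2>4\pi+5$, then $S$ has a fibration with
general fiber $\PP^1$, of which $Y$ is a section.
\end{thm}

\begin{thm}[Nagata~\cite{Nag}]\label{thm:Nag}
A $\PP^1$-bundle over a smooth projective curve of genus $\pi$ has a
section of self-intersection at most $\pi$.
\end{thm}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Throughout this section $s\ge2$, $d>s(s-1)$, and $d$ is larger than a
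suitable absolute constant. The constants implied by $O(\cdot)$ are
absolute. We set
\begin{align*}
y:=\frac ds,\qquad x:=\frac{d^2}{s}=dy.
\end{align*}
Since $s<\sqrt d+1$, we may assume that
\begin{align}\label{range}
s^2\le1.002\,d,\qquad s\le1.002\,y,\qquad \sqrt d\le1.001\,y.
\end{align}
In particular $y\to\infty$ and $d/x\to0$ as $d\to\infty$, uniformly in $s$.
For integers $\sigma\ge1$ and $a\ge0$, put
\begin{align*}
\Phi_\sigma(a):=\sum_{i=0}^a(d+1-i\sigma)
=(a+1)\left(d+1-\frac{a\sigma}{2}\right).
\end{align*}
The function $\Phi_s$ attains its maximum at $a_0:=\lfloor y\rfloor$, and
$D(d,s)=\Phi_s(a_0)+4s$. The trapezoidal rule for the convex function
$t\mapsto(d+1-ts)_+$ gives
\begin{align}\label{D:lower}
D(d,s)\ge\frac{(d+1)^2}{2s}+\frac{d+1}{2}+4s\ge\frac x2+\frac d2+y.
\end{align}

\subsection{Curves on rational scrolls}
We begin with the lower bound.

\begin{prop}\label{prop:lower}
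There is a family of dimension $D(d,s)$ of smooth connected curves of
degree $d$ which lie on no surface of degree less than $s$.
\end{prop}
\begin{proof}
Let $S\subset\PP^{s+1}$ be the balanced rational normal scroll of degree
$s$, with hyperplane class $H$ and fiber $F$. Then $S$ is $\mathbb{F}_0$
or $\mathbb{F}_1$, so $\dim\Aut(S)=6$. Four general sections of $H$ define a
finite birational map onto a surface $\Sigma\subset\PP^3$ of degree $s$.
As $S$ is the normalization of $\Sigma$, these surfaces form a family of
dimension
\begin{align*}
4(s+2)-1-6=4s+1.
\end{align*}

The linear system $|a_0H+(d-a_0s)F|$ is very ample, and has dimension
$\Phi_s(a_0)-1$. The map $S\to\PP^3$ is ramified at finitely many points,
and the pairs of points which it identifies form a set of dimension at most
one. So a general member of the linear system maps isomorphically onto a
smooth curve $C\subset\Sigma$ of degree $d$. By B\'ezout's theorem and
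$d>s(s-1)$, the curve $C$ lies on no surface of degree less than $s$.

The members which lie on a second surface of degree $s$ are components of
divisors cut out on $S$ by such surfaces. By (\ref{range}), they depend on
at most
\begin{align*}
\binom{s+3}{3}\le0.17\,x+O(d)<\Phi_s(a_0)-1
\end{align*}
parameters. So a general $C$ determines $\Sigma$, and we obtain a family of
dimension $(4s+1)+(\Phi_s(a_0)-1)=D(d,s)$.
\end{proof}

\subsection{Truncated resolutions}
In this and the next two subsections, $C$ is an integral curve of degree
$d$ which lies on no surface of degree less than $s$. We fix a rank two
bundle $E$ on $\widetilde C$ such that
\begin{align}\label{det}
\det E\cong\omega(-R)\quad\text{for some divisor }R\ge0.
\end{align}
The graded module $\bigoplus_tH^0(E(t))$ is Cohen-Macaulay of dimension two.
Its minimal free resolution gives an exact sequence on $\PP^3$,
\begin{align*}
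0\to F_2\to F_1\to F_0\to f_*E\to0,\qquad
F_i=\bigoplus_j\oO(-j)^{\beta_{ij}}.
\end{align*}
We place $F_i$ in degree $-i$. Let $G$ consist of the summands of $F_0$ with
$j\le1$, and the summands of $F_1$ and $F_2$ with $j\le2$. By minimality,
$G$ is a subcomplex. Writing $G'$ for the quotient complex, we have a
distinguished triangle
\begin{align}\label{tri}
G\to f_*E\to G'.
\end{align}

\begin{lem}\label{lem:G}
(i) We have $G\in\bB$, and all its Harder-Narasimhan factors have positive
slope.

(ii) If $A\subset G$ is semistable of positive slope, then the
composition $A\to G\to f_*E$ is non-zero.

(iii) The map $H^0(G)\to H^0(E)$ is an isomorphism, and $\chi(G)=h^0(E)$.

(iv) We have $w(G)\le d$.
\end{lem}
\begin{proof}
(i) Clearly $\hH^{-2}(G)=0$, and $\hH^0(G)$ is a quotient of a sum of
$\oO(-j)$ with $j\le1$. By (\ref{tri}) we have
$\hH^{-1}(G)\cong\hH^{-2}(G')$, which is a subsheaf of a sum of $\oO(-j)$
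with $j\ge3$. Hence $G\in\bB$.

The complex $G$ is an iterated extension of non-negative shifts of
$\oO(-2)[1]$ and of $\oO(-j)$ with $j\le1$. None of these has a non-zero map
to a semistable object of slope $\le0$, so neither has $G$.

(ii) Otherwise $\Hom(A,G'[-1])\ne0$. But $G'[-1]$ is an iterated extension
of objects $\oO(-j)[1]$ with $j\ge3$, which have negative slope, and of
negative shifts of objects of $\bB$. None of these receives a non-zero map
from $A$.

(iii) The terms of $G'$ have cohomology only in degree three, so
$H^i(G')=0$ for $i\le0$. Thus $H^i(G)\cong H^i(E)$ for $i\le0$. The terms of
$G$ have no higher cohomology, so $H^i(G)=0$ for $i>0$.

(iv) Put $n_j=\sum_i(-1)^i\beta_{ij}$. The identity
$\binom{k+2}{3}-\binom k3=k^2$, with $k=2-j$, shows that
\begin{align*}
2w(G)=\sum_{j\le1}n_j(2-j)^2=h^0(E(1))-h^0(E(-1))=:\rho(E).
\end{align*}
The number $\rho(E)$ is the rank of the restriction of $H^0(E(1))$ to a
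general quadric section. By (\ref{det}), $E$ is a subsheaf of full rank of
$E^\vee\otimes\omega$. Taking the quadric section disjoint from $R$, we get
$\rho(E)\le\rho(E^\vee\otimes\omega)$. On the other hand, Serre duality
gives
\begin{align*}
\rho(E)+\rho(E^\vee\otimes\omega)=\chi(E(1))-\chi(E(-1))=4d.
\end{align*}
Therefore $\rho(E)\le2d$.
\end{proof}

The complex $G$ does not depend on $\alpha$. We now fix $\alpha$ so small
that
\begin{align}\label{alpha}
u(G)+\frac\alpha2c(G)\le d+1.
\end{align}

\subsection{Semistable objects of large slope}

\begin{lem}\label{lem:supp}
Let $A\in\bB$ be semistable with $\nu(A)>c(A)/2$. Then $\hH^0(A)$ is a
torsion sheaf. Let $Z\subset\hH^0(A)$ be its maximal subsheaf of dimension
$\le1$, and set
\begin{align*}
T:=\hH^0(A)/Z,\qquad c':=c(\hH^{-1}(A)[1]),\qquad c'':=c(T).
\end{align*}
Then $c(A)=c'+c''$, and
\begin{align}\label{u:lower}
u(A)\ge\ch_2(Z)-\frac12c'^2+\nu(A)c''.
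\end{align}
Here the last term is read as zero if $T=0$.
\end{lem}
\begin{proof}
Suppose that $\hH^0(A)$ has positive rank. Let $U$ be the last factor of
its Harder-Narasimhan filtration for slope stability. It is a quotient of
$A$ in $\bB$, so the classical Bogomolov inequality gives
\begin{align*}
\nu(A)\le\nu(U)\le\frac{w(U)}{c(U)}\le\frac{c(U)}{2r(U)}\le\frac{c(A)}2.
\end{align*}
This is a contradiction.

The slope Harder-Narasimhan factors $U_i$ of $\hH^{-1}(A)$ satisfy
$c(U_i)\le0$ and $\sum c(U_i)=-c'$. Hence
\begin{align*}
u(\hH^{-1}(A))\le\sum_iw(U_i)\le\sum_i\frac{c(U_i)^2}{2r(U_i)}
\le\frac12c'^2.
\end{align*}
We have $u(Z)=\ch_2(Z)$. Since $T$ is a quotient of $A$ in $\bB$, we also
have $u(T)\ge\nu(A)c''$. Adding the three contributions gives
(\ref{u:lower}).
\end{proof}

Suppose in addition that $A$ has a non-zero map to $f_*Q$, for a vector
bundle $Q$ on $\widetilde C$. The map factors through $\hH^0(A)$, whose
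support therefore contains $C$. The sheaf $T$ is zero or pure of dimension
two, and $c''$ is the degree of its divisorial support. So at least one of
the following holds:
\begin{align}\label{alt}
C\subset\Supp T\ \text{ and }\ c''\ge s,\qquad\text{or}\qquad
C\subset\Supp Z\ \text{ and }\ \ch_2(Z)\ge d.
\end{align}

\begin{lem}\label{lem:small}
Let $A\in\bB$ be semistable of positive slope, with a non-zero map to
$f_*Q$ for a vector bundle $Q$ on $\widetilde C$. If $u(A)\le0.37\,d$, then
$\nu(A)\le0.431\,y$.
\end{lem}
\begin{proof}
If $\nu(A)\le c(A)/2$, then $\nu(A)^2\le u(A)/2\le0.185\,d$, and the claim
follows from (\ref{range}). Otherwise $u(A)\ge c(A)^2/2$, and
Lemma~\ref{lem:supp} applies. In the second case of (\ref{alt}) we would
have
\begin{align*}
u(A)\ge d-\frac12c(A)^2\ge d-u(A),
\end{align*}
against our assumption. Hence $c(A)\ge s$, and
$\nu(A)\le u(A)/s\le0.37\,y$.
\end{proof}

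\subsection{Rank two bundles with many sections}
The following proposition is the main step of the proof.

\begin{prop}\label{prop:key}
If $h^0(E)\ge0.495\,x$, then there is a line subbundle $L_0\subset E$ such
that
\begin{align*}
h^0(E)-h^0(L_0)\le0.107\,x.
\end{align*}
\end{prop}
\begin{proof}
Let $G_1\subset\cdots\subset G_l=G$ be the Harder-Narasimhan filtration.
By Lemma~\ref{lem:G}~(i), $u$ is non-negative on all of its factors.

First we estimate the invariants of $G_1$. If $\nu(G_1)\le0.74\,y$, then
Lemma~\ref{lem:chi} and (\ref{alpha}) give
\begin{align*}
h^0(E)=\chi(G)\le\frac23\cdot0.74\,y(d+1)<0.495\,x.
\end{align*}
So $\nu(G_1)>0.74\,y$. Since $u(G_1)\le d+1$, we obtain
\begin{align}\label{c:G1}
c(G_1)\le\frac{u(G_1)}{0.74\,y}\le1.36\,s,\qquad c(G_1)^2\le1.86\,d.
\end{align}
By (\ref{range}) we have $\nu(G_1)>c(G_1)/2$. Hence Lemma~\ref{lem:supp}
applies to $G_1$, and by Lemma~\ref{lem:G}~(ii) so does (\ref{alt}).
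We use the notation $Z$, $T$, $c'$, $c''$ for $A=G_1$. We claim that
\begin{align}\label{u:G1}
u(G_1)>0.631\,d.
\end{align}
Otherwise the first inequality of (\ref{c:G1}) gives $c(G_1)\le0.853\,s$.
Then we are in the second case of (\ref{alt}), and (\ref{u:lower}) gives
$u(G_1)\ge d-0.365\,d>0.631\,d$, a contradiction.

Next we show that the image of $\hH^0(G_1)\to f_*E$ has rank one on $C$.
Let $\eta$ be the generic point of $C$. If the rank is two, then
$\hH^0(G_1)_\eta$ needs at least two generators over the two dimensional
regular local ring $\oO_{\PP^3,\eta}$. There are three possibilities.
\begin{itemize}
\item The module $Z_\eta$ has length $\ge2$. Then (\ref{u:lower}) and
(\ref{c:G1}) give $u(G_1)\ge2d-0.93\,d>d+1$, which is impossible.
\item Both $Z_\eta$ and $T_\eta$ are non-zero. Then $c''\ge s$ and
$c'\le0.36\,s$. So (\ref{u:lower}) gives
$u(G_1)\ge d-0.07\,d+0.74\,d>d+1$, which is again impossible.
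\item The module $T_\eta$ needs at least two generators. As $T$ is pure,
$T_\eta$ has projective dimension one. Its minimal presentation is a square
matrix of size $\ge2$, with entries in the maximal ideal. Taking the
determinant, we see that the divisorial support of $T$ has multiplicity
$\ge2$ along $C$. Since $c''<2s$, only one of its components contains $C$,
and this component occurs with multiplicity one. It is therefore singular
along $C$. Its general plane section is an integral plane curve of degree
$\le c''$ with at least $d$ singular points. Hence $c''^2\ge2d$,
contradicting (\ref{c:G1}).
\end{itemize}
So there is a line subbundle $L_0\subset E$ such that the map
$G_1\to f_*(E/L_0)$ vanishes.

Let $i\ge1$ be maximal such that $G_i\to f_*(E/L_0)$ vanishes.
By (\ref{alpha}) and (\ref{u:G1}),
\begin{align*}
u(G/G_i)+\frac\alpha2c(G/G_i)\le0.37\,d.
\end{align*}
If $i<l$, then $G_{i+1}/G_i$ has a non-zero map to $f_*(E/L_0)$, so its
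slope is at most $0.431\,y$ by Lemma~\ref{lem:small}.
Lemma~\ref{lem:chi} now gives
\begin{align}\label{chi:quot}
\chi(G/G_i)\le\frac23\cdot0.431\cdot0.37\,x\le0.107\,x.
\end{align}
This also holds if $i=l$.

Finally we pass from Euler characteristics to sections. The factors of
$G_i$ have positive slope, so
$H^2(G_i)=\Hom(G_i,\oO(-4)[1])^\vee=0$. Thus $\chi(G_i)\le h^0(G_i)$.
As $\oO$ and $G/G_i$ lie in $\bB$, we have $H^{-1}(G/G_i)=0$. So $H^0(G_i)$
injects into $H^0(G)=H^0(E)$, and by the choice of $i$ its image lies in
$H^0(L_0)$. Therefore
\begin{align*}
h^0(E)-h^0(L_0)\le\chi(G)-\chi(G_i)=\chi(G/G_i),
\end{align*}
and we conclude by (\ref{chi:quot}).
\end{proof}

\subsection{Surfaces swept out by the family}
In the rest of this section, $B$ is a family as in
Subsection~\ref{subsec:normal}, of curves of degree $d$ on no surface of
degree less than $s$. We assume that
\begin{align*}
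M:=\dim B\ge D(d,s).
\end{align*}
For general $b\in B$, let $W\subset H^0(N)$ be the image of (\ref{char}).
The bundle $E=N(-2)$ satisfies (\ref{det}). By (\ref{D:lower}),
\begin{align*}
h^0(E)\ge h^0(N)-4d\ge\frac x2-4d\ge0.495\,x.
\end{align*}
Let $L_0$ be given by Proposition~\ref{prop:key}, and put
\begin{align*}
L:=L_0(2)\subset N,\qquad W_L:=W\cap H^0(L),\qquad\mu:=\dim W_L.
\end{align*}
We have $M-\mu\le h^0(N)-h^0(L)\le0.107\,x+4d$. Hence
\begin{align}\label{mu}
M-\mu\le0.11\,x,\qquad\mu\ge0.39\,x.
\end{align}

\begin{lem}\label{lem:surface}
There is a rational map $b\mapsto\Sigma_b$ from $B$ to a family of integral
surfaces in $\PP^3$, with $C_b\subset\Sigma_b$. For general $b$, its fiber
through $b$ is smooth at $b$ with tangent space $W_L$.
\end{lem}
\begin{proof}
Put $n=\lfloor0.11\,x\rfloor$, and let $k\in\{n,n+1\}$. Consider the
evaluation map on the $k$-fold fiber product,
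\begin{align*}
\cC\times_B\cdots\times_B\cC\to(\PP^3)^k.
\end{align*}
By generic smoothness, its fiber through a general point
$(b,P)=(b,p_1,\dots,p_k)$ is smooth at that point. The tangent space is
identified with the space $W(-P)$ of sections in $W$ vanishing on $P$.
The image of $W$ in $H^0(N/L)$ has dimension $M-\mu\le k$, so none of its
non-zero elements vanishes on $P$. Thus $W(-P)=W_L(-P)$, and this space has
dimension $\mu-k>0$.

Let $Y$ be the component of the fiber through $(b,P)$. We have shown that,
at a general point of $Y$, the tangent space generates a subsheaf of rank
one of the normal bundle. So $\cC\times_BY\to\PP^3$ has generic rank two,
and the closure of its image is an integral surface $\Sigma_{b,P}$.

Forgetting any one of $n+1$ general points maps $Y$ into the corresponding
component for $n$ points, and so does not change the surface. It follows
that, for $k=n$, the surface $\Sigma_{b,P}$ is independent of each $p_i$.
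We denote it by $\Sigma_b$.

By construction $\Sigma_b$ is constant along $Y$. So the tangent space of
the fiber of $b\mapsto\Sigma_b$ contains $W_L(-P)$ for all general $P$.
These subspaces span $W_L$, since $\mu>n$. Conversely, the first order
deformations of $C_b$ along the fiber are tangent to $\Sigma_b$. For general
$b$, the curve $C_b$ is not contained in the singular locus of $\Sigma_b$,
because it moves in $\Sigma_b$. Hence these deformations generate a
subsheaf of rank one of $N$, whose saturation must be $L$.
\end{proof}

We fix a general fiber $B'$ of this map, with surface $\Sigma$. Then
\begin{align}\label{fiber}
\dim B'=\mu,\qquad \dim\{\Sigma_b: b\in B\}=M-\mu.
\end{align}
Let $S$ be the minimal resolution of the normalization of $\Sigma$. Let $K$
be its canonical class, and $H$ the pull-back of the hyperplane class.
We have $\sigma:=H^2\ge s$.

The rational map $\cC|_{B'}\dashrightarrow S$ is defined outside a subset
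of codimension two, hence in a neighborhood of a general fiber. So for
general $b\in B'$ we get a morphism $\varphi\colon\widetilde C_b\to S$,
birational onto a curve $\Gamma$ with $H\cdot\Gamma=d$. By the Hodge index
theorem,
\begin{align}\label{Hodge}
\Gamma^2\le d^2/\sigma\le x.
\end{align}

\subsection{Numerical estimates}

\begin{prop}\label{prop:num}
We have $\Gamma^2\ge2x/3$ and
\begin{align}\label{M:bound}
M\le\frac12(\Gamma^2-K\cdot\Gamma)+O(s).
\end{align}
\end{prop}
\begin{proof}
Let $g$ be the genus of $\widetilde C_b$. Consider the line bundles
\begin{align*}
\Lambda:=\omega\otimes\varphi^*\oO_S(-K),\qquad Q:=\varphi^*\oO_S(K+4H).
\end{align*}
Write $\ell=\deg\Lambda$, $q=\deg Q$ and $h=h^0(Q)-2$. Since
$g\le p_a(\Gamma)$, we have
\begin{align}\label{lq}
\ell\le\Gamma^2\le x,\qquad 2g-2=\ell+q-4d.
\end{align}
The normal sheaf of $\varphi$ modulo torsion is $\Lambda(-R')$, where the
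ramification divisor $R'$ of $\varphi$ satisfies $R'\le R$. It embeds in
$L$, and the sections in $W_L=T_bB'$ come from it. It follows that $N/L$
embeds in $\det N\otimes\Lambda^{-1}(R')=Q(R'-R)$. Therefore
\begin{align*}
\mu\le h^0(\Lambda),\qquad M-\mu\le h^0(Q).
\end{align*}
As $h^1(\Lambda)=h^0(Q(-4))\le h+2$, the Riemann-Roch theorem yields
\begin{align}\label{muM}
\mu\le\frac{\ell-q}{2}+2d+h+2,\qquad M\le\frac{\ell-q}{2}+2d+2h+4.
\end{align}

The bundle $Q(-1)$ has a non-zero section, since $N(-1)$ is globally
generated. So has $\Lambda(-1)$, since $h^0(\Lambda)\ge\mu>d$. Thus both
$Q$ and $\Lambda$ define birational maps, and (\ref{Cast}) applies to them.
We claim that
\begin{align}\label{h:small}
h<0.24\,q.
\end{align}

Suppose first that $h\ge q/3$. Then (\ref{Cast}) for $Q$ gives $g\le q$,
so $g\ge\ell-4d$ by (\ref{lq}). On the other hand
$h^0(\Lambda)-2\ge0.38\,\ell$ by (\ref{mu}), so (\ref{Cast}) for $\Lambda$
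gives $g\le0.86\,\ell$. Hence $\ell=O(d)$. This contradicts
$\ell\ge\mu-1\ge0.39\,x-1$.

Suppose next that $0.24\,q\le h<q/3$. Then (\ref{Cast}) gives
\begin{align*}
g\le3q-6h+(q-4h)_+\le3.04\,q-6h.
\end{align*}
By (\ref{lq}) we obtain $12h\le5.08\,q-\ell+4d$. Together with
$h\ge0.24\,q$, this shows that $\ell\le2.2\,q+4d$. Now (\ref{muM}) gives
\begin{align*}
\mu\le\frac{5\ell-0.92\,q}{12}+O(d)\le0.382\,\ell+O(d),
\end{align*}
which contradicts (\ref{mu}). This proves (\ref{h:small}).

By (\ref{muM}) and (\ref{h:small}),
\begin{align*}
\frac x2\le M\le\frac\ell2-0.02\,q+2d+4.
\end{align*}
Since $\ell\le x$ and $q>0$, we get $q=O(d)$ and $\ell\ge x-O(d)$.
In particular $\Gamma^2\ge2x/3$ and $g\ge x/3$. One more application of
(\ref{Cast}) gives
\begin{align*}
h\le\frac{q^2}{2g}=O(d^2/x)=O(s).
\end{align*}
Since $q-4d=K\cdot\Gamma$, the second inequality of (\ref{muM}) now implies
(\ref{M:bound}).
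\end{proof}

\subsection{Reduction to scrolls}

\begin{prop}\label{prop:scroll}
The surface $S$ is a $\PP^1$-bundle over a smooth curve, and its fiber $F$
satisfies $H\cdot F=1$.
\end{prop}
\begin{proof}
Suppose first that $J:=K+H$ is nef. A general plane section of $\Sigma$
pulls back to a smooth connected curve on $S$, of some genus $\pi$.
We have $2\pi-2=J\cdot H\ge0$. If $\sigma>4\pi+5$, then the general fiber
of the fibration in Theorem~\ref{thm:Har} has degree $-1$ with respect to
$J$, which is impossible. Hence $J\cdot H\ge(s-9)/2$.

Write $J=t_1\Gamma+J'$ and $H=t_2\Gamma+H'$, with $J'$ and $H'$ orthogonal
to $\Gamma$. Here $t_1,t_2\ge0$. The intersection form is negative definite
on $\Gamma^\perp$, and $J^2,H^2\ge0$. So the Cauchy-Schwarz inequality gives
$J'\cdot H'\le t_1t_2\Gamma^2$, and thus $J\cdot H\le2t_1t_2\Gamma^2$.
In other words,
\begin{align}\label{JG}
J\cdot\Gamma\ge\frac{\Gamma^2\,(J\cdot H)}{2d}\ge\frac{y\,(s-9)_+}{6}.
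\end{align}
By (\ref{Hodge}) and (\ref{M:bound}), we have
$M\le(x+d-J\cdot\Gamma)/2+O(s)$. Comparing with (\ref{D:lower}) and using
(\ref{JG}), we obtain
\begin{align*}
y\left(1+\frac{(s-9)_+}{12}\right)=O(s).
\end{align*}
Thus $y=O(1)$, which is false for large $d$.

So $K+H$ is not nef. As $H$ is nef, the cone theorem gives an extremal ray
on which both $K$ and $K+H$ are negative. It is not spanned by a
$(-1)$-curve, since such a curve would have $H$-degree zero, against the
minimality of $S$. If it is spanned by the fiber $F$ of a $\PP^1$-bundle,
then $H\cdot F=1$ because $H$ is big.

In the remaining case $S=\PP^2$. Then $H$ is the class of a conic, as
$\sigma\ge2$, and so $s\le\sigma=4$. The images of $\PP^2$ under four
quadratic forms depend on at most $24-1-8=15$ parameters.
By (\ref{fiber}),
\begin{align*}
M\le\frac{d^2}8+\frac{3d}4+15.
\end{align*}
By the first inequality of (\ref{D:lower}), this is less than $D(d,s)$ for
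$s\le4$ and large $d$.
\end{proof}

\subsection{The dimension formula}
Together with Proposition~\ref{prop:lower}, the next result completes the
proof of Theorem~\ref{thm:main}.

\begin{thm}
We have $M=D(d,s)$, and $\Sigma$ is a rational scroll of degree $s$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:scroll}, we can write $S=\PP(\eE)$ and
$H=\oO(1)$. Here $\eE$ is a rank two bundle of degree $\sigma$ on a curve of
some genus $\pi$. Numerically,
\begin{align*}
K\equiv-2H+(\sigma+2\pi-2)F,\qquad \Gamma\equiv aH+(d-a\sigma)F,
\end{align*}
with $a\ge0$. A direct computation gives
\begin{align*}
\frac12(\Gamma^2-K\cdot\Gamma)=\Phi_\sigma(a)-1-a\pi.
\end{align*}
So (\ref{M:bound}) and $M\ge\Phi_s(a_0)$ imply
\begin{align*}
\bigl(\Phi_s(a_0)-\Phi_s(a)\bigr)+(\sigma-s)\frac{a(a+1)}2+a\pi=O(s).
\end{align*}
The three terms on the left are non-negative, so each of them is $O(s)$.
The polynomial $\Phi_s$ is quadratic with leading coefficient $-s/2$, hence
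$a=y+O(1)$. Since $y\to\infty$ and $s=O(y)$, we conclude that
\begin{align}\label{final}
\sigma=s,\qquad a\pi=O(s),\qquad\pi=O(1).
\end{align}

It remains to estimate the two dimensions in (\ref{fiber}).
By Theorem~\ref{thm:Nag} there is an exact sequence
\begin{align*}
0\to\eE_1\to\eE\to\eE_2\to0,
\end{align*}
where $\eE_i$ is a line bundle of degree $e_i$, and $e_2-e_1\le\pi$.
The direct image of a line bundle numerically equivalent to $\Gamma$ is a
twist of $\Sym^a\eE$. It is filtered by line bundles of degrees
\begin{align*}
\gamma_i=ie_1+(a-i)e_2+d-as,\qquad0\le i\le a.
\end{align*}
These form an arithmetic progression with mean $d-as/2\ge d/2-O(s)$.
The number $\gamma_0$ is the intersection number of $\Gamma$ with the
section defined by $\eE_2$. It is non-negative, since $\Gamma$ is integral
and $a\ge2$. If $e_1\ge e_2$, it follows that all $\gamma_i\ge0$.
If $e_1<e_2$, each $\gamma_i$ differs from the mean by at most
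$a\pi/2=O(s)$, and so is positive. In either case all $\gamma_i\ge0$, and at
most one of them vanishes. Note that
\begin{align*}
\sum_{i=0}^a(\gamma_i+1)=\Phi_s(a).
\end{align*}

The surface $\Sigma$ is determined by a map of degree $s$ from the base
curve to the Grassmannian of lines in $\PP^3$. The pull-back of the tangent
bundle of the Grassmannian is globally generated, of rank $4$ and degree
$4s$. So it has at most $4s+4$ independent sections. For a fixed base
curve, such maps therefore depend on at most $4s+4$ parameters.

Suppose that $\pi\ge1$. Then a line bundle of degree $\gamma\ge1$ on the
base has at most $\gamma$ independent sections. The Picard variety of $S$
has dimension $\pi$, and the base has at most $3\pi$ moduli. Hence
\begin{align*}
\mu\le\sum_i\gamma_i+\pi=\Phi_s(a)-a-1+\pi,\qquad M-\mu\le4s+4+3\pi.
\end{align*}
By (\ref{final}) we get $M\le D(d,s)-a+O(1)<D(d,s)$, a contradiction.

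So $\pi=0$, and $\Sigma$ is a rational scroll of degree $s$. Now
$\mu\le\Phi_s(a)-1$. Taking the automorphisms of $\PP^1$ into account, we
also have $M-\mu\le4s+1$. Therefore
\begin{align*}
M\le\Phi_s(a)+4s\le D(d,s),
\end{align*}
as required.
\end{proof}

\section{Appendix}\label{sec:append}

\subsection{Comparison with curves of maximal genus}
Let $d=sk$ with $k>s$. The complete intersections of type $(s,k)$ attain
the bound (\ref{intro:GP}). By the Riemann-Roch theorem on a smooth surface
of degree $s$, they form a family of dimension
\begin{align}\label{CI}
\frac{d^2}{2s}-\frac{(s-4)d}{2}+\binom{s-1}{3}+\binom{s+3}{3}-1.
\end{align}
The curves of Proposition~\ref{prop:lower} have genus
\begin{align*}
(k-1)(d-1)-s\binom k2=\frac{d^2}{2s}-\frac d2-k+1.
\end{align*}
For $k=s+1$ and large $s$, the complete intersections thus have genus about
$s^3$ and depend on about $s^3/3$ parameters. For the curves on scrolls,
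both numbers are about $s^3/2$. The reason is that the canonical class of
the surface enters the adjunction formula and the Riemann-Roch formula with
opposite signs. The double curve of a projected scroll lowers the genus,
but enlarges the linear system.

\subsection{Exceptions in small degree}
The hypothesis $d\ge d_0$ cannot be dropped from Theorem~\ref{thm:main}.
For $(d,s)=(12,3)$ we have
\begin{align*}
D(12,3)=12+(13+10+7+4+1)=47.
\end{align*}
By (\ref{CI}), the complete intersections of a cubic and a quartic form a
family of dimension $49$.

\begin{thebibliography}{99}

\bibitem{AC}
E.~Arbarello and M.~Cornalba.
\newblock Su una congettura di Petri.
\newblock {\em Comment.~Math.~Helv.}, Vol.~56, pp.~1--38, 1981.

\bibitem{ACGH}
E.~Arbarello, M.~Cornalba, P.~Griffiths, and J.~Harris.
\newblock {\em Geometry of algebraic curves, Vol.~I}.
\newblock Springer, 1985.

\bibitem{BMS}
A.~Bayer, E.~Macr\`i, and P.~Stellari.
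\newblock The space of stability conditions on abelian threefolds, and on
some Calabi-Yau threefolds.
\newblock {\em Invent.~Math.}, Vol.~206, pp.~869--933, 2016.

\bibitem{BMT}
A.~Bayer, E.~Macr\`i, and Y.~Toda.
\newblock Bridgeland stability conditions on threefolds I:
Bogomolov-Gieseker type inequalities.
\newblock {\em J.~Algebraic Geom.}, Vol.~23, pp.~117--163, 2014.

\bibitem{EH}
D.~Eisenbud and J.~Harris.
\newblock The dimension of the Chow variety of curves.
\newblock {\em Compositio Math.}, Vol.~83, pp.~291--310, 1992.

\bibitem{ES}
D.~Eisenbud and F.-O.~Schreyer.
\newblock Betti numbers of graded modules and cohomology of vector bundles.
\newblock {\em J.~Amer.~Math.~Soc.}, Vol.~22, pp.~859--888, 2009.

\bibitem{FL}
S.~Feyzbakhsh and C.~Li.
\newblock Higher rank Clifford indices of curves on a K3 surface.
\newblock {\em Selecta Math.}, Vol.~27, 2021.

\bibitem{GP}
L.~Gruson and C.~Peskine.
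\newblock Genre des courbes de l'espace projectif.
\newblock In {\em Algebraic geometry (Troms{\o}, 1977)}, Lecture Notes in
Math., Vol.~687, pp.~31--59. Springer, 1978.

\bibitem{Har}
R.~Hartshorne.
\newblock Curves with high self-intersection on algebraic surfaces.
\newblock {\em Publ.~Math.~IH\'ES}, Vol.~36, pp.~111--125, 1969.

\bibitem{Leh}
B.~Lehmann.
\newblock Asymptotic behavior of the dimension of the Chow variety.
\newblock {\em Adv.~Math.}, Vol.~308, pp.~815--835, 2017.

\bibitem{Mac}
E.~Macr\`i.
\newblock A generalized Bogomolov-Gieseker inequality for the
three-dimensional projective space.
\newblock {\em Algebra Number Theory}, Vol.~8, pp.~173--190, 2014.

\bibitem{MS}
E.~Macr\`i and B.~Schmidt.
\newblock Derived categories and the genus of space curves.
\newblock {\em Algebr.~Geom.}, Vol.~7, pp.~153--191, 2020.

\bibitem{Nag}
M.~Nagata.
\newblock On self-intersection number of a section on a ruled surface.
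\newblock {\em Nagoya Math.~J.}, Vol.~37, pp.~191--196, 1970.

\bibitem{Per}
D.~Perrin.
\newblock Courbes passant par $m$ points g\'en\'eraux de $\PP^3$.
\newblock {\em M\'em.~Soc.~Math.~France}, No.~28--29, 1987.

\bibitem{Toda}
Y.~Toda.
\newblock Bogomolov-Gieseker-type inequality and counting invariants.
\newblock {\em J.~Topol.}, Vol.~6, pp.~217--250, 2013.

\end{thebibliography}
\end{document}
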